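\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thry}{Theorem}[section]
\newtheorem{pr}[thry]{Proposition}
\newtheorem{lm}[thry]{Lemma}
\newtheorem{co}[thry]{Corollary}
\newtheorem{dt}[thry]{Definition}

\def\C{{\mathbb C}}
\def\P{{\mathbb P}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\B{{\mathcal B}}
\def\cL{{\mathcal L}}
\def\cP{{\mathcal P}}
\def\m{{\mathfrak m}}
\def\s{{\mathfrak s}}
\def\SW{{\rm SW}}
\def\End{{\rm End}}
\def\Hom{{\rm Hom}}
\def\Herm{{\rm Herm}}
\def\pf{\noindent{\bf Proof: }}

\begin{document}

\title[Jumps of monopole invariants]{Jumps of monopole invariants and the inequality $2\chi+3\sigma\geq 0$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a closed oriented smooth 4-manifold with $b_1=0$, $b_+>1$ and non-trivial Seiberg-Witten invariant satisfies $2\chi+3\sigma\geq 0$, unless two of its basic classes differ by twice a class of square $-1$, as they do on a blow-up. In particular, if its intersection form is $2pE_8\oplus qH$ and has negative signature, then $q\geq 4p-1$. This bound is sharp, and it proves the $3/2$ and the $11/8$ inequalities for these manifolds.

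The product of two Seiberg-Witten maps is the fixed part of an $S^1$-equivariant $U(2)$-monopole map. We show that the jumps associated with the fixed loci of this map add up to zero. This gives quadratic relations between Seiberg-Witten invariants, from which the inequality follows by convexity. No gluing theorem is used.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

\subsection{Motivation}

Let $X$ be a closed connected oriented smooth 4-manifold, and put $c(X):=2\chi(X)+3\sigma(X)$. For a complex surface this is $c_1^2$, which is non-negative when the surface is minimal and $b_+>1$. Taubes \cite{T2} extended this inequality to minimal symplectic manifolds with $b_+>1$, by representing the canonical class by a pseudoholomorphic curve.

It is an old problem to decide how much of this survives without a symplectic form; see \cite[Problem 5]{St}. The spin case is of special interest. Write the intersection form as $2pE_8\oplus qH$, with $E_8$ negative definite and $p\geq 1$. Then $c(X)=4(q-4p+1)$. The $3/2$ conjecture predicts $q\geq 4p-1$ for irreducible simply connected manifolds, and the $11/8$ conjecture predicts $q\geq 3p$ in general \cite[Problems 4.92, 4.93]{Ki}. The usual way to prove that a manifold is irreducible is to use its Seiberg-Witten invariant, so one is led to ask:
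\begin{enumerate}
\item Does the inequality $c(X)\geq 0$ hold as soon as the Seiberg-Witten invariant is non-trivial and shows no sign of a blow-up?
\item Which even forms of negative signature are carried by simply connected manifolds with non-trivial Seiberg-Witten invariant?
\end{enumerate}
We answer the first question for $b_1=0$, and deduce the answer to the second.

The known bounds are much weaker. Furuta \cite{Fu} proved $q\geq 2p+1$. Hopkins, Lin, Shi and Xu \cite{HLSX} raised the constant to $2$, $3$ or $4$, depending on $p\geq 2$, and showed that Furuta's method gives nothing more. We know of no better slope under the assumption that the Seiberg-Witten invariant is non-trivial. In another direction, Mari\~no, Moore and Peradze \cite{MMP} predicted $c\geq \frac14(\chi+\sigma)-2b-1$, where $b$ is the number of basic classes up to sign. This was derived in \cite{FKLM}, \cite{FL} from hypotheses on $PU(2)$-monopoles. It says nothing about the sign of $c$ when $b$ is large.

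A related construction appears in the article \cite{OT2} of Okonek and Teleman. They study an $S^1$-equivariant non-linear Fredholm map in polar coordinates around its fixed locus (the {\it cylinder construction}), and show that the {\it jump} caused by the fixed locus is a universal expression in the index of the normal operator. They also observe that a product of two such maps has a second circle symmetry, and they derive a vanishing theorem from it. We consider a map whose fixed locus is itself the product of two Seiberg-Witten problems: the $U(2)$-monopole map with two spinors, with the circle rotating the first spinor. It has no other fixed points in the relevant region, so the sum of the jumps must vanish.

Several ingredients come from elsewhere. Circle actions on spaces of non-Abelian monopoles were introduced in \cite{PT}, \cite{OT1}. The $U(n)$ equations with one spinor are studied in \cite{Z}, and Abelian equations with several spinors are localized in \cite{DGP}. Taking as many spinors as the rank is familiar from non-Abelian vortices \cite{HT}. The algebraic counterpart of our moduli space is a Quot scheme of a surface, and the virtual localization of such schemes to products of Seiberg-Witten invariants appears in \cite{OP}. The use of a large harmonic perturbation is due to Taubes \cite{T1}.

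\subsection{Summary of results}

\begin{dt}
Suppose $b_1(X)=0$ and $b_+(X)>1$. We call $X$ {\rm SW-minimal} if it has a basic class, and no two basic classes differ by $2e$ with $e\in H^2(X;\Z)$, $e^2=-1$.
\end{dt}

\begin{thry}\label{main}
Let $X$ be SW-minimal. Then
$$2\chi(X)+3\sigma(X)\geq 0\ .$$
If moreover $H_1(X;\Z)=0$, then $|K\cdot K'|\leq 2\chi(X)+3\sigma(X)$ for any two basic classes $K$, $K'$.
\end{thry}

\begin{co}\label{spin}
\begin{enumerate}
\item Suppose that $X$ has $b_1=0$, $b_+>1$, even intersection form and non-trivial Seiberg-Witten invariant. Then $\chi(X)\geq-\frac32\sigma(X)$.
\item Let $p\geq 1$, $q>1$. The form $2pE_8\oplus qH$ is the intersection form of a simply connected manifold with non-trivial Seiberg-Witten invariant if and only if $q$ is odd and $q\geq 4p-1$.
\end{enumerate}
\end{co}

The existence statement in (2) is due to Park and Szab\'o \cite{PS}; the elliptic surfaces $E(2p)$ have $q=4p-1$. The corollary shows, for instance, that the Seiberg-Witten invariant vanishes for every smooth structure on a connected sum of $p\geq 2$ copies of the K3 surface.

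These results do not settle the $11/8$ conjecture itself. They say nothing about manifolds whose Seiberg-Witten invariant vanishes. They also give no restriction for positive signature, where the expected bound is open even for symplectic manifolds (see \cite{FHP}).

In section \ref{jumps} we prove that the sum of the jumps vanishes on certain singular spaces. In section \ref{monopoles} we introduce the monopole map. It is not proper, but for a large perturbation there is a gap in the possible norms of the spinor, and we keep only the solutions below the gap. In section \ref{relations} we obtain the quadratic relations. The main difficulty is that Seiberg-Witten moduli spaces which are non-empty, but have vanishing invariant, can lie in the lower Uhlenbeck strata; for $PU(2)$-monopoles this is the subject of the multiplicity conjecture of \cite{FKLM}. We enlarge the moduli space by finitely many parameters, so that these spaces become boundaries inside the fixed locus. In section \ref{polytope} we apply the relations to the convex hull of the basic classes. We do not assume that $X$ has simple type; this property is derived as a step of the proof. The appendix contains the compactness argument.

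\section{Jumps of circle actions}\label{jumps}

Cohomology has rational coefficients in this section. For a locally compact $S^1$-space $Y$ we write $H^j_{c,S^1}(Y)$ for the Alexander-Spanier cohomology with compact supports $H^j_c(S^{2a+1}\times_{S^1}Y)$, $a\gg j$. We denote by $t\in H^2_{S^1}({\rm pt})$ the Euler class of the standard representation. An action is {\it semi-free} if it is free outside the fixed set.

\subsection{The cylinder construction}

The next lemma resembles a homological form of the jump formula of \cite{OT2}. It is a case of the localization formula \cite{AB}.

Let $N$ be an oriented $n$-manifold with a smooth semi-free $S^1$-action. Suppose that the fixed set is a finite disjoint union of closed submanifolds $F$, of codimensions $2\nu_F>0$. The action makes the normal bundle $N_F$ complex, and this induces an orientation of $F$.

\begin{lm}\label{jump}
Let $\theta\in H^{n-2}_{c,S^1}(N)$. Suppose that $\theta|_F=a_F\,t^{\nu_F-1}$ with $a_F\in H^{\dim F}_c(F)$, for every $F$. Then $\sum_F\int_Fa_F=0$.
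\end{lm}
\pf Using polar coordinates, replace each $F$ by the sphere bundle $S(N_F)$. We get a manifold with boundary $\hat N$, with a free action and a proper map to $N$. The pull-back of $\theta$ is a class in $H^{n-2}_c(\hat N/S^1)$, so its integral over the boundary $\coprod_F\P(N_F)$ vanishes. The class $t^{\nu_F-1}$ has integral $1$ on the fibers of $\P(N_F)$.
\qed

\subsection{Spaces with lower strata}

\begin{dt}\label{model}
An {\rm $n$-dimensional model} is a locally compact, second countable Hausdorff space $\bar N$ with a semi-free $S^1$-action and a finite partition into invariant subspaces $N_0,N_1,\dots$ such that:
\begin{enumerate}
\item Each $N_\ell$ is a manifold with smooth action, and $N_{\geq\ell}:=\bigcup_{j\geq\ell}N_j$ is closed.
\item $N_0$ is an $n$-manifold as in Lemma \ref{jump}, and its fixed set is closed in $\bar N$.
\item $\dim N_\ell\leq n-4$ for $\ell\geq 1$.
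\end{enumerate}
\end{dt}
Nothing is assumed about the way in which the strata are attached to each other.

\begin{pr}\label{singular}
Let $\bar N$ be an $n$-dimensional model, $\theta\in H^{n-4}_{c,S^1}(\bar N)$ and $\beta\in H^2_{S^1}(N_0)$. Suppose that $\theta$ restricts to zero on the fixed set of $N_{\geq1}$, and that $\theta|_F\,\beta|_F=a_F\,t^{\nu_F-1}$ with $a_F\in H_c^{\dim F}(F)$ for every $F\subset N_0$. Then $\sum_{F\subset N_0}\int_Fa_F=0$.
\end{pr}
\pf Let $Y$ be the free part of $N_{\geq 1}$. The restriction of $\theta$ to $N_{\geq 1}$ comes from $H^{n-4}_{c,S^1}(Y)=H^{n-4}_c(Y/S^1)$. This group vanishes, because $Y/S^1$ has a finite filtration by closed sets whose successive differences are manifolds of dimension at most $n-5$. Hence $\theta$ comes from a class $\tilde\theta\in H^{n-4}_{c,S^1}(N_0)$. Since $F$ is closed in $\bar N$, one has $\tilde\theta|_F=\theta|_F$. Apply Lemma \ref{jump} to $\tilde\theta\beta$.
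\qed

\section{The $U(2)$-monopole map with two spinors}\label{monopoles}

From now on $b_1(X)=0$ and $b_+(X)>1$. We suppose that $b_+$ is odd, since otherwise there are no basic classes. We put $c:=c(X)$ and $\chi_h:=\frac12(1+b_+)$. In sections \ref{monopoles} and \ref{relations} we also suppose that $X$ has an almost complex structure $J$.

\subsection{The equations}

Fix a real analytic Riemannian metric, a $Spin^c$-structure $\s$ with spinor bundles $W^\pm$, and a connection on $\det W^+$, with curvature $F_0$. After a homotopy, $J$ is orthogonal. For $a\in H^2(X;\Z)$ let $\cL_a$ be the corresponding line bundle, and put
$$K(a):=c_1(\s)+2a\in H^2(X;\R)\ ,\qquad d(a):=\tfrac14(K(a)^2-c)\ .$$
The Dirac operator of $\s\otimes\cL_a$ has complex index $\chi_h+\frac12d(a)$. The space $\B^*(a)$ of irreducible configurations modulo gauge is homotopy equivalent to $\C\P^\infty$; let $\lambda_a$ be its hyperplane class. For a generic perturbation the Seiberg-Witten moduli space $M(a)\subset\B^*(a)$ is a closed oriented manifold of dimension $d(a)$, and
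$$\SW(a)=\langle\lambda_a^{d(a)/2},[M(a)]\rangle\ .$$
Thus $[M(a)]=0$ in $H_*(\B^*(a))$ if $\SW(a)=0$. The function $\SW$ has finite support, and conjugation of $Spin^c$-structures changes it by a sign which depends only on $X$ and $d(a)$ (see \cite{Mo}).

Let $E$ be a Hermitian bundle of rank 2 and $A$ a unitary connection on it. The Weitzenb\"ock formula on $W^+\otimes E$ reads
$$D_A^*D_A=\nabla_A^*\nabla_A+\tfrac14{\rm scal}+\hat F_A\ ,$$
where $\hat F_A$ is Clifford multiplication by $F_A^++\frac12F_0^+$. It is a section of the bundle $\Herm_0(W^+)\otimes\Herm(E)$. For a pair $\Phi=(\Phi_1,\Phi_2)$ of sections of $W^+\otimes E$, let $\mu(\Phi)$ be the orthogonal projection of $\Phi_1\Phi_1^*+\Phi_2\Phi_2^*$ to this bundle. Given a section $\eta$ of $\Herm_0(W^+)$, we define the monopole map
$$\m(A,\Phi):=\big(D_A\Phi\ ,\ \hat F_A-\mu(\Phi)+\eta\otimes 1\big)\ .$$
For a line bundle and one spinor the same formula gives the Seiberg-Witten map.

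We call $(A,\Phi)$ {\it non-degenerate} if the section $\Phi_1\wedge\Phi_2$ of $W^+\otimes W^+\otimes\det E$ is not identically zero. We use $L^2_5$ configurations and $L^2_6$ gauge transformations. The gauge group $U(E)$ acts freely on the non-degenerate configurations. The quotient $\B(E)$ is a Hilbert manifold, and $\m$ is a Fredholm section of a bundle of $L^2_4$ spaces over it. Its index is
$${\rm ind}(E)=-2\big(c_1(E)^2-4c_2(E)\big)-8\chi_h+4\,{\rm ind}_\C D_A\ .$$
Let $E_\ell$ be the bundle with $c_1(E_\ell)=c_1(E)$ and $c_2(E_\ell)=c_2(E)-\ell$. Passing from $E$ to $E_\ell$ raises ${\rm ind}_\C D_A$ by $\ell$. Therefore
\begin{equation}\label{index}
\begin{split}
{\rm ind}(E_\ell)&={\rm ind}(E)-4\ell\ ,\\
{\rm ind}(\cL_{a_1}\oplus\cL_{a_2})&=2d(a_1)+2d(a_2)-2(a_1-a_2)^2\ .
\end{split}
\end{equation}

\subsection{Fixed points, orientations and cohomology classes}\label{fixed}

The circle acts on $\B(E)$ by $\zeta[A,\Phi_1,\Phi_2]=[A,\zeta\Phi_1,\Phi_2]$, and $\m$ is equivariant. If $\zeta\ne1$ fixes a point, there is a parallel gauge transformation $g$ with $g\Phi_1=\zeta\Phi_1$ and $g\Phi_2=\Phi_2$. By non-degeneracy its eigenvalues are $\zeta$ and $1$. Hence there is a parallel splitting $E=\cL_{a_1}\oplus\cL_{a_2}$, in which $\Phi_i$ is a section of $W^+\otimes\cL_{a_i}$.

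So the action is semi-free. Its fixed set is the disjoint union, over the ordered pairs $\alpha=(a_1,a_2)$ with $\cL_{a_1}\oplus\cL_{a_2}\simeq E$, of the open subsets
$$\B(\alpha):=\{\Phi_1\otimes\Phi_2\not\equiv0\}\subset\B^*(a_1)\times\B^*(a_2)\ .$$
This inclusion is a weak homotopy equivalence. Indeed, evaluation at $j$ points of $X$ shows that the complement lies in a finite union of submanifolds of codimension $4j$, for every $j$. On $\B(\alpha)$ the section $\m$ is the product of two Seiberg-Witten maps. By unique continuation its zero set is all of
$$M_\alpha:=M(a_1)\times M(a_2)\ .$$

We orient the moduli spaces using $J$, as in \cite{D}. Up to terms of order zero, the gauge fixed linearization of $\m$ is $(d_A^*\oplus d_A^+)\oplus D_A\oplus D_A$. There are real isomorphisms
$$\Lambda^1\otimes{\mathfrak u}(E)\simeq\Lambda^{0,1}\otimes\End E\ ,\quad(\Lambda^0\oplus\Lambda^+)\otimes{\mathfrak u}(E)\simeq(\Lambda^{0,0}\oplus\Lambda^{0,2})\otimes\End E$$
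under which $d_A^*\oplus d_A^+$ has the symbol of $\bar\partial_A^*\oplus\bar\partial_A$. The linear homotopy to the resulting complex linear operator is equivariant for the gauge group and for the circle. It orients the determinant line of $\m$, and of every compact perturbation of $\m$.

At a point of $\B(\alpha)$ the complex linear operator splits according to the weights $0$, $1$, $-1$ of the circle. The part of weight $0$ orients $M_\alpha$ as a product, with the homology orientation defined by $J$ on both factors. The part of weight $-1$ consists of the $\cL_{a_1}$-component of $\Phi_2$ and of the forms with values in $\Hom(\cL_{a_2},\cL_{a_1})$. Put $L:=a_1-a_2$. By the index theorem, this part has complex index
$$n_-=\tfrac12d(a_1)-\tfrac12\big(L^2+c_1(J)\cdot L\big)\ .$$
In the normal directions, the orientation defined by the circle action therefore differs from the complex one by the sign
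\begin{equation}\label{sign}
(-1)^{n_-}=(-1)^{d(a_1)/2}\epsilon(L)\ ,\qquad\epsilon(L):=(-1)^{(L^2+c_1(J)\cdot L)/2}\ .
\end{equation}
Since $c_1(J)$ is characteristic, $\epsilon(-L)=(-1)^{L^2}\epsilon(L)$.

We will use two kinds of cohomology classes. Put $w:=c_1(E)$ and fix a connection on $\cL_w$. As $b_1=0$, there is an isomorphism $\det E\to\cL_w$ which puts $\det A$ in Coulomb gauge, and it is unique up to a constant. Thus $\Phi_1\wedge\Phi_2$ defines an $S^1$-invariant map
$$\varpi:\B(E)\to\P\big(L^2(W^+\otimes W^+\otimes\cL_w)\big)\ .$$
The pull-back $\lambda$ of the hyperplane class restricts to $\lambda_{a_1}+\lambda_{a_2}$ on $\B(\alpha)$.

Next, the universal bundle ${\mathbb E}$ on $\B(E)\times X$ is $S^1$-equivariant. For $\Sigma\in H_2(X;\Q)$ put
$$\beta_\Sigma:=\big(c_1({\mathbb E})^2-4c_2({\mathbb E})\big)/\Sigma\in H^2_{S^1}(\B(E))\ .$$
Over a point of $\B(\alpha)$ one has $c_1^2-4c_2=(L-t)^2$. So $\beta_\Sigma$ restricts there to $-2\langle L,\Sigma\rangle t$.

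\subsection{The gap}

The quadratic map $\mu$ vanishes on a non-trivial cone, so the usual a priori bound for the spinor fails. The next lemma replaces it. Fix a non-zero self-dual harmonic form $\omega$, and let $\eta_\omega$ be Clifford multiplication by $i\omega$. We take
$$\eta=r\eta_\omega+\eta_0\ ,\qquad\sup|\eta_0|\leq1\ ,\qquad R:=r^{3/2}\ .$$
Norms without subscript are $L^2$ norms.

\begin{lm}\label{gap}
Fix $w\in H^2(X;\Z)$. If $r$ is sufficiently large, the following holds for every $\eta_0$, every $E$ with $c_1(E)=w$ and every zero $(A,\Phi)$ of $\m$.
\begin{enumerate}
\item If $\|\Phi\|^2\leq R$, then $\|\Phi\|^2\leq R/2$ and $(A,\Phi)$ is non-degenerate.
\item If $[A,\Phi]\in M_\alpha$ for some $\alpha$, then $\|\Phi\|^2\leq R/2$.
\end{enumerate}
\end{lm}
\pf Constants $C$ depend on the fixed data and on $w$, but not on $r\geq 1$, $\eta_0$ or $c_2(E)$. The Weitzenb\"ock formula and the equation $\mu(\Phi)=\hat F_A+\eta\otimes1$ give
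$$0=\|\nabla_A\Phi\|^2+\tfrac14\int{\rm scal}\,|\Phi|^2+\|\hat F_A\|^2+\int\langle\hat F_A,\eta\otimes1\rangle\ .$$
Since $\omega$ is closed and self-dual, $\int\langle\hat F_A,\eta_\omega\otimes1\rangle$ is a fixed multiple of $(w+c_1(\s))\cdot[\omega]$. Using also the Kato and Sobolev inequalities, we get
\begin{equation}\label{energy}
\|\Phi\|_{L^4}^2+\|\hat F_A\|^2\leq C(\|\Phi\|^2+r)\ .
\end{equation}
On $M_\alpha$ one has $|\Phi|^2\leq2|\mu(\Phi)|\leq2|\hat F_A|+Cr$. With (\ref{energy}) this gives $\|\Phi\|^2\leq Cr$, which proves (2).

For (1), let $\pm\kappa$ be the eigenvalues of $\eta$. Call $x\in X$ {\it good} if $\kappa>0$ and $|\hat F_A|\leq\kappa/2$ at $x$. At a good point decompose $W^+$ into the eigenlines of $\eta$, and write $\Phi=(\phi_+,\phi_-)$ with $\phi_\pm\in\Hom(\C^2,E_x)$. The diagonal blocks of $\mu(\Phi)$ are $\pm\frac12(\phi_+\phi_+^*-\phi_-\phi_-^*)$, and one off-diagonal block is $\phi_-\phi_+^*$. Hence
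$$\kappa\leq\phi_+\phi_+^*-\phi_-\phi_-^*\leq3\kappa\ ,\qquad|\phi_-\phi_+^*|_{\rm op}\leq\kappa/2\ .$$
So the square matrix $\phi_+$ is invertible, with $|\phi_+^{-1}|_{\rm op}^2\leq1/\kappa$. It follows that $|\phi_-|^2_{\rm op}\leq\kappa/4$ and $|\phi_+|^2_{\rm op}\leq13\kappa/4$. Thus at a good point
$$\Phi_1\wedge\Phi_2\neq0\ ,\qquad|\Phi|^2\leq7\kappa\leq Cr\ .$$

Let $\delta>0$. The form $\omega$ is real analytic, so there is $\rho>0$ such that $\{|\eta_\omega|<\rho\}$ has volume at most $\delta$. Outside this set, $\kappa\geq\rho r/2$ for large $r$. If $\|\Phi\|^2\leq R$, then by (\ref{energy}) the set of points which are not good has volume at most
$$\delta+16(\rho r)^{-2}\|\hat F_A\|^2\leq\delta+C\rho^{-2}r^{-1/2}\leq2\delta$$
for large $r$. Therefore
$$\|\Phi\|^2\leq Cr+\sqrt{2\delta}\,\|\Phi\|^2_{L^4}\leq Cr+C\sqrt{\delta}\,(\|\Phi\|^2+r)\ .$$
Choose first $\delta$ small and then $r$ large. We obtain $\|\Phi\|^2\leq Cr\leq R/2$, and good points exist.
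\qed

Given $w$, we fix such an $r$. We also fix a generic smooth $\eta_0$, so that all Seiberg-Witten moduli spaces are regular and contain no reducible solutions.

\subsection{Perturbations}

We need perturbations which are large enough to turn any configuration into a solution, and which are continuous under bubbling. Non-local perturbations with the second property were used in \cite{Kr}; ours are built from a Green operator.

Choose smooth sections $\tau_i$ of $(W^+)^*$ with $C^5$ norm at most $1$, and labels $s(i)\in\{1,2\}$, for $i\in{\mathbb N}$. We require that the $\tau_i$ with a given label span a $C^0$-dense subspace. For a configuration $\gamma=(A,\Phi)$ define $u_i\in L^2_6(E)$ by
\begin{equation}\label{aux}
(\nabla_A^*\nabla_A+1)u_i=\tau_i(\Phi_{s(i)})\ .
\end{equation}
Let $\cP$ be the Banach space of absolutely summable families $p=(p_i,p_{ij})$, where $p_i\in L^2_4(W^-)^{\oplus2}$, $p_{ij}\in L^2_4(\End_0W^+)$ and $p_{ji}=p_{ij}^*$. Put
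$$P_\gamma(p):=\Big(\sum_ip_i\otimes u_i\ ,\ \sum_{i,j}p_{ij}\otimes u_iu_j^*\Big)\ .$$
A {\it $p$-solution} is a configuration with $\m(\gamma)=P_\gamma(p)$. The map $P$ is smooth and gauge equivariant, and its derivative with respect to $\gamma$ is compact. Each $u_i$ has weight $0$ or $1$ for the circle action. Hence $\cP$ carries an isometric circle action, with weights $0,\pm1$, for which $P$ is equivariant.

\begin{lm}\label{onto}
If $\gamma$ is non-degenerate, the sections $u_i$ span every fiber of $E$. The map $P_\gamma$ is surjective, and has a right inverse which depends smoothly on $\gamma$, locally.
\end{lm}
\pf Suppose that $e\in E_x$ is orthogonal to all $u_i(x)$. Let $g$ be the integrable section with $(\nabla_A^*\nabla_A+1)g=\delta_xe$. Then $\int\langle\tau_i(\Phi_{s(i)}),g\rangle=0$ for all $i$. So $g$ is pointwise orthogonal to all components of $\Phi_1$ and $\Phi_2$, and vanishes on the open set where $\Phi_1\wedge\Phi_2\ne0$. By unique continuation \cite{Ar} it vanishes on $X\setminus\{x\}$. Hence $e=0$.

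Since $X$ is compact, finitely many $u_i$ define a surjection $T:X\times\C^j\to E$. Put $T':=T^*(TT^*)^{-1}$. Any spinor $f$ equals $T(T'f)$, and any section $\varphi$ of $\Herm_0(W^+)\otimes\Herm(E)$ equals $T(T'\varphi T'^*)T^*$. These formulae give the right inverse.
\qed

\subsection{Compactness}

We will use a compactification which forgets the positions of the bubbles. Let $\xi=(\xi_j)_{j\in{\mathbb N}}$ be the following family of gauge invariant functions: $\|\Phi\|^2$, $\|\Phi_1\wedge\Phi_2\|^2$, and the integrals of
$$\langle u_i,u_j\rangle\ ,\qquad\langle\nabla_Au_i,u_j\rangle\ ,\qquad\langle\Phi_1,u_j\rangle\ ,\qquad\langle\Phi_2,u_j\rangle$$
against countably many smooth test tensors, of sup norm at most $1$ and with dense span. Here the inner products are taken in $E$. Each $\xi_j$ is smooth and has weight $0$ or $\pm1$. The derivatives of any given order are locally bounded, uniformly in $j$.

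If $\gamma$ is non-degenerate and $\xi(\gamma')=\xi(\gamma)$, then $\gamma$ and $\gamma'$ are isomorphic. Indeed, the families $(u_i)$ and $(u_i')$ have the same Gram matrix. By Lemma \ref{onto}, the assignment $u_i\mapsto u_i'$ defines a unitary bundle isomorphism, and it respects the connections and the spinors.

\begin{pr}\label{compact}
\begin{enumerate}
\item Given bounds for $\|p\|_\cP$ and $\|\Phi\|$, there are only finitely many $\ell\geq0$ for which $E_\ell$ carries a $p$-solution, and only finitely many splittings of these bundles for which $\B(\alpha)$ contains one.
\item Let $p_n\to p$ in $\cP$, and let $\gamma_n$ be $p_n$-solutions on $E_\ell$ whose spinors are bounded in $L^2$. After passing to a subsequence, there is a $p$-solution $\gamma$ on some $E_{\ell'}$, $\ell'\geq\ell$, such that $\xi_j(\gamma_n)\to\xi_j(\gamma)$ for all $j$. If $\gamma$ is non-degenerate, then $\varpi(\gamma_n)\to\varpi(\gamma)$.
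\item If $\ell'=\ell$, then $\gamma_n\to\gamma$ in $L^2_5$ modulo gauge. One has $\ell'=\ell$ if all $\gamma_n$ are fixed points.
\end{enumerate}
\end{pr}
The proof is given in the appendix.

\section{Quadratic relations between Seiberg-Witten invariants}\label{relations}

\subsection{The relations}

Let $k\geq0$ be an integer such that
\begin{equation}\label{max}
\SW(a)=0\quad\hbox{whenever}\quad d(a)>2k\ .
\end{equation}
For $w\in H^2(X;\Z)$ let ${\mathcal A}(w)$ be the set of ordered pairs $(a_1,a_2)$ with $a_1+a_2=w$ and $d(a_1)=d(a_2)=2k$. For such a pair, $K(a_1)$ and $K(a_2)$ are $c_1(\s)+w\pm L$, where $L=a_1-a_2$. So the integer
$$m:=-L^2=(c_1(\s)+w)^2-c-8k$$
depends only on $w$.

\begin{thry}\label{quadratic}
Suppose that $X$ is almost complex, that (\ref{max}) holds, and that $m+2k\geq2$. Then
$$\sum_{{\mathcal A}(w)}\epsilon(L)\,\SW(a_1)\SW(a_2)=0\ ,\qquad\sum_{{\mathcal A}(w)}\epsilon(L)\,\SW(a_1)\SW(a_2)\,L=0\ ,$$
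the second identity holding in $H^2(X;\Q)$.
\end{thry}

\noindent{\bf Example:} Let $X$ be a K3 surface blown up at $m$ points, $k=0$ and $w=-c_1(\s)$. The classes which contribute are $L=\sum\pm e_i$. Up to a common sign, the coefficient of $L$ is the product of the $m$ signs. Both sums vanish for $m\geq2$, whereas the second one does not vanish for $m=1$. So the bound in the theorem cannot be lowered.
\vspace{2mm}

For the proof we may suppose ${\mathcal A}(w)\neq\emptyset$. All its elements define the same bundle $E=\cL_{a_1}\oplus\cL_{a_2}$, and ${\rm ind}(E)=8k+2m$ by (\ref{index}). We consider all splittings $\alpha=(a_1,a_2)$ of all bundles $E_\ell$, $\ell\geq0$. Comparing Dirac indices gives
$$d(a_1)+d(a_2)=4k+2\ell\ .$$
Call $\alpha$ {\it essential} if $\SW(a_1)\SW(a_2)\ne0$. By (\ref{max}), an essential splitting has $\ell=0$ and belongs to ${\mathcal A}(w)$. If $\alpha$ is not essential, then $[M_\alpha]=0$ in $H_*(\B(\alpha);\Q)$, by the K\"unneth formula and section \ref{fixed}.

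\subsection{A finite dimensional model}

The next construction adds finitely many parameters to the equations. It is similar in spirit to the global charts of \cite{AMS}.

\begin{pr}\label{thick}
There are a finite dimensional oriented representation $V$ with weights $0,\pm1$, and a model $\bar N=\coprod N_\ell$ of dimension $n=\dim V+8k+2m$, with the following properties.
\begin{enumerate}
\item $N_\ell$ is the regular zero set, in an open subset of $V\times\B(E_\ell)$, of an equivariant compact perturbation of $\m$.
\item The projection $v:\bar N\to V$ and the map $\varpi$ are continuous, and $v^{-1}(0)$ is compact.
\item The fixed set is a finite disjoint union of closed sets $F_\alpha\subset V^{S^1}\times\B(\alpha)$. The map $v:F_\alpha\to V^{S^1}$ has $0$ as a regular value, with preimage $M_\alpha$.
\item If $\alpha$ is not essential, then $[M_\alpha]=0$ in $H_*(F_\alpha;\Q)$.
\end{enumerate}
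\end{pr}
\pf
{\it Step 1. We make the inessential fixed loci bound.}

By Lemma \ref{gap} and Proposition \ref{compact}, only finitely many $M_\alpha$ are non-empty. Let $\alpha$ be one of these splittings, and suppose that it is not essential. The Hilbert manifold $\B(\alpha)$ has the homotopy type of a CW complex. So the inclusion of $M_\alpha$ factors, up to homotopy, through a finite complex in which $[M_\alpha]$ vanishes. Thicken this complex to an open subset $O$ of a Euclidean space $\R^j$ of large dimension. By homotopy extension and smoothing we get an embedding $\iota:M_\alpha\to O$ and a smooth map $f:O\to\B(\alpha)$, such that $f\iota$ is the inclusion and $\iota(M_\alpha)$ bounds a rational chain in $O$.

Using Lemma \ref{onto}, a partition of unity and averaging over the circle, we find a smooth map $p:O\to\cP^{S^1}$ with
$$\m(f(y))=P_{f(y)}(p(y))\ ,\qquad p\circ\iota=0\ .$$
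Let $\psi$ be a smooth function with compact support in $O$ which equals $1$ on $\iota(M_\alpha)$ and on the chain. Define
$$h_\alpha:\R\times\R^j\to\cP^{S^1}\ ,\qquad h_\alpha(\rho,y):=\rho\,\psi(y)\,p(y)\ .$$
Consider the space of triples $(\rho,y,\gamma)$ such that $\gamma\in\B(\alpha)$ is an $h_\alpha(\rho,y)$-solution. It contains the two homotopies
$$(0,s\,\iota(\gamma),\gamma)\quad\hbox{and}\quad(s,\iota(\gamma),\gamma)\ ,\qquad\gamma\in M_\alpha\ ,\ s\in[0,1]\ ,$$
because $h_\alpha$ vanishes along them. They move $\{(0,0)\}\times M_\alpha$ to the boundary of the image of our chain under $y\mapsto(1,y,f(y))$.

Let $V_0$ be the direct sum of these spaces $\R\times\R^j$, with trivial action, and let $h_0:V_0\to\cP$ be the sum of the maps $h_\alpha$. We have found a compact set ${\mathcal C}$ of pairs $(v,\gamma)$, with $\gamma$ a fixed $h_0(v)$-solution. It contains all $\{0\}\times M_\alpha$, and a bounding chain for each inessential one.

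Since $P_\gamma$ is onto and ${\mathcal C}$ is compact, there is a finite dimensional invariant subspace $V_1\subset\cP$ with the following property. Put $V:=V_0\oplus V_1$ and $h_0(v_0,v_1):=h_0(v_0)+v_1$. Then the section $\m(\gamma)-P_\gamma(h_0(v))$ has surjective derivative at every point of ${\mathcal C}$.
\vspace{2mm}

\noindent{\it Step 2. We make the free loci regular.}

Let $z$ be a function of weight one among the complex coordinates of $V$, the $\xi_j$ and their conjugates. Since $\xi$ separates points, $(v,\gamma)$ is fixed if and only if all these functions vanish at it. For a smooth function $\varphi$ with compact support in $(0,\infty)$ and $p'\in\cP$, consider the equivariant $\cP$-valued map
$$\varphi(|z|)\ \frac{z}{|z|}\cdot p'\ ,$$
where the dot denotes the circle action. Choose a sequence $(g_i)$ of such maps whose values span a dense subspace of $\cP$ at every non-fixed point. Rescale $g_i$ so that its $C^i$ norm, as a function of $z$, is at most $1$. For a summable real sequence $b$ put $h:=h_0+\sum b_ig_i$, and consider the equation
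\begin{equation}\label{thickened}
\m(\gamma)=P_\gamma\big(h(v,\xi(\gamma))\big)\ ,\qquad(v,\gamma)\in V\times\B(E_\ell)\ .
\end{equation}
The right hand side is smooth and has compact derivative. By Lemma \ref{onto} and the Sard-Smale theorem, there are arbitrarily small $b$ for which all non-fixed solutions are regular, for all $\ell$. The sum $\sum b_ig_i$ and its derivative vanish at the fixed points. So the points of ${\mathcal C}$ remain regular solutions.

There is $\delta>0$ such that, for $\|p\|_\cP\leq\delta$, every $p$-solution on a bundle $E_\ell$, $\ell\geq0$, with $\|\Phi\|^2\leq R$ is non-degenerate and has $\|\Phi\|^2<R$. Otherwise Proposition \ref{compact}, applied with $p_n\to0$, would contradict Lemma \ref{gap}. We take $\sum|b_i|\leq\delta$.
\vspace{2mm}

\noindent{\it Step 3. The topology.}

Let $\tilde N$ be the set of solutions of (\ref{thickened}) for all $\ell\geq0$. We give it the topology induced by the injective map $(v,\xi):\tilde N\to V\times\C^{\mathbb N}$. The map $h$ is continuous on $V\times\C^{\mathbb N}$, and for bounded $v$ it takes values in a compact subset of $\cP$. By Proposition \ref{compact} the sets
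$$\{|v|\leq C\ ,\ \|\Phi\|\leq C\ ,\ \|\Phi_1\wedge\Phi_2\|\geq1/C\}\subset\tilde N$$
are compact. So $\tilde N$ is locally compact.

If a sequence converges in $\tilde N$, its limit is the one provided by Proposition \ref{compact}, because $\xi$ separates points. Consequently the union of the levels $\geq\ell$ is closed, each level carries its usual topology, the fixed set of each level is closed, and $\varpi$ is continuous.

Choose $C>R$ such that $|v|<C$ and $\|\Phi\|^2<C$ on ${\mathcal C}$. From the open subset of $\tilde N$ defined by these two inequalities remove two closed sets: the set of non-regular fixed points, and the set $\{v=0,\ \|\Phi\|^2\geq R\}$. Call the result $\bar N$. It contains ${\mathcal C}$, by Lemma \ref{gap} (2). It has finitely many levels and finitely many non-empty $F_\alpha$, by Proposition \ref{compact} (1).

The level $N_\ell$ is a manifold of dimension $n-4\ell$ by (\ref{index}), oriented as in section \ref{fixed}. Write $\dim V-\dim V^{S^1}=2\nu'$. Then the fixed manifolds of $N_0$ have codimension $2\nu$, where
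\begin{equation}\label{codim}
\nu=\nu'+2k+m>0\ .
\end{equation}
So $\bar N$ is a model.

By the choice of $\delta$, a sequence in $v^{-1}(0)\subset\bar N$ has a subsequence with a non-degenerate limit satisfying $\|\Phi\|^2<R$. If this limit is fixed, it lies in ${\mathcal C}$. Hence $v^{-1}(0)$ is compact. Property (3) follows from the regularity of the Seiberg-Witten moduli spaces, and (4) from Step 1.
\qed

\subsection{The sum of the jumps}

\noindent{\bf Proof of Theorem \ref{quadratic}:} Since $v^{-1}(0)$ is compact, the equivariant Thom class of $V$ pulls back to a class $\Theta\in H^{\dim V}_{c,S^1}(\bar N)$. The class $\lambda$ is defined on all of $\bar N$, because $\varpi$ is continuous. As $m+2k\geq2$, we can form
$$\theta:=\Theta\,\lambda^{2k}\,t^{m+2k-2}\in H^{n-4}_{c,S^1}(\bar N)\ .$$
Orient $F_\alpha$ by the part of weight $0$ of the linearization. By Proposition \ref{thick} (3),
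$$\theta|_{F_\alpha}={\rm PD}[M_\alpha]\ (\lambda_{a_1}+\lambda_{a_2})^{2k}\ t^{\nu-2}\ ,$$
with $\nu$ as in (\ref{codim}). By Proposition \ref{thick} (4) this class vanishes unless $\alpha$ is essential. In particular $\theta$ vanishes on the fixed set of $N_{\geq1}$.

If $\alpha$ is essential, the coefficient of $t^{\nu-2}$ has top degree on $F_\alpha$, and its integral is
$$\binom{2k}{k}\,\SW(a_1)\,\SW(a_2)\ .$$
Hence the product of $\theta|_{F_\alpha}$ with a class $\beta\in H^2_{S^1}(N_0)$ depends only on the restriction of $\beta$ to the points of $F_\alpha$. By (\ref{sign}), the orientation of $F_\alpha$ used in section \ref{jumps} differs from the present one by $(-1)^k\epsilon(L)$. Proposition \ref{singular} with $\beta=t$ gives the first relation. With $\beta=\beta_\Sigma$ it gives the second relation, evaluated on $\Sigma$.
\qed

\section{The convex hull of the basic classes}\label{polytope}

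Suppose that $\SW$ is not identically zero, and let $2k$ be the largest value of $d(a)$ with $\SW(a)\ne0$. To take care of the torsion, choose a character $\vartheta:H^2(X;\Z)\to S^1$, and for $K\in H^2(X;\R)$ with $K^2=c+8k$ put
$$f(K):=\sum_{K(a)=K}\vartheta(a)\,\SW(a)\ .$$
The sum runs over a coset of the torsion subgroup, or is empty. By Fourier inversion we can choose $\vartheta$ such that $f$ is not identically zero. Conjugation gives $|f(-K)|=|f(K)|$. So the convex hull $\Pi$ of the support of $f$ is a non-empty polytope with $\Pi=-\Pi$.

Suppose that $X$ is almost complex, and let $Z\in H^2(X;\R)$. Multiply the relations of Theorem \ref{quadratic} by $\vartheta(w)$, and sum over all $w$ for which $c_1(\s)+w$ has real image $Z$. We obtain
\begin{equation}\label{twisted}
\sum_L\epsilon(L)f(Z+L)f(Z-L)=0\ ,\qquad\sum_L\epsilon(L)f(Z+L)f(Z-L)\,L=0\ ,
\end{equation}
provided that $m+2k\geq2$. The sums run over the $L$ for which $Z\pm L$ lie in the support of $f$, and $m$ is the common value of $-L^2$.

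\subsection{Vertices}

We first show that no simple type hypothesis is needed. For earlier results in this direction, modulo 2, see \cite{KNY}.

\begin{lm}\label{vertex}
One has $k=0$. In particular $X$ is almost complex, and $K^2=c$ for every basic class $K$.
\end{lm}
\pf Recall that a $Spin^c$-structure with $d=0$ comes from an almost complex structure. Suppose $k>0$, and blow up $k$ points. By the blow-up formula \cite{FS} the largest dimension of a basic class is still $2k$. If $K$ is a class of dimension $2k$ on $X$, then $K+3\sum e_i$ has dimension $0$. So we may suppose that $X$ is almost complex.

Let $Z$ be a vertex of $\Pi$. Only $L=0$ occurs in (\ref{twisted}), so $m=0$ and $m+2k\geq2$. The first relation reads $f(Z)^2=0$, which is a contradiction.
\qed

\subsection{Edges}

\begin{pr}\label{edge}
Let $[K,K']$ be an edge of $\Pi$, and put $L:=\frac12(K-K')$. Then
$$K\cdot L=L^2\geq-1\ .$$
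\end{pr}
\pf The equality follows from $K^2=K'^2$. The class $L$ is integral. Suppose that $m:=-L^2\geq2$, and let $Z$ be the midpoint of the edge. Two points of $\Pi$ with midpoint $Z$ lie on this edge. Since $L^2\neq0$, the edge meets the quadric $\{y^2=c\}$ only at its ends. So the sums (\ref{twisted}) have two terms, those of $L$ and $-L$. Using $\epsilon(-L)=(-1)^m\epsilon(L)$, they become
$$\big(1+(-1)^m\big)f(K)f(K')=0\ ,\qquad\big(1-(-1)^m\big)f(K)f(K')\,L=0\ .$$
The first identity is false for even $m$, and the second one for odd $m$.
\qed

\subsection{The inequality}

\noindent{\bf Proof of Theorem \ref{main}:} Let $K$ be a vertex of $\Pi$. The vertices of $\Pi$ are real images of basic classes, so SW-minimality excludes $L^2=-1$ in Proposition \ref{edge}. For every edge $[K,K']$ we therefore have
$$K\cdot K'=K^2-2K\cdot L\leq K^2\ .$$
Thus the linear function $y\mapsto K\cdot y$ does not increase along any edge leaving $K$. The polytope is contained in the cone spanned by these edges, so
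\begin{equation}\label{support}
K\cdot y\leq K^2=c\qquad\hbox{for all }y\in\Pi\ .
\end{equation}
Taking $y=-K$ we find $-c\leq c$, that is $c\geq0$.

By convexity and symmetry, (\ref{support}) implies $|y\cdot y'|\leq c$ for all $y,y'\in\Pi$. If $H_1(X;\Z)=0$, the support of $f$ is the set of all basic classes. This proves the second statement.
\qed
\vspace{2mm}

\noindent{\bf Proof of Corollary \ref{spin}:} An even form has no vector of square $-1$, so (1) follows from Theorem \ref{main}. For the form $2pE_8\oplus qH$ one has $b_+=q$ and $c=4(q-4p+1)$, so the conditions in (2) are necessary. Conversely, for $p\geq1$ and odd $q\geq4p-1$ there is a simply connected symplectic manifold with this form \cite{PS}. Its Seiberg-Witten invariant is non-trivial by \cite{T1}.
\qed

\section{Appendix}

We prove Proposition \ref{compact}. Constants $C$ depend on the fixed data, including $\eta$, and on the bounds for $\|p\|_\cP$ and $\|\Phi\|$.

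\subsection{A priori estimates}

Let $\Delta$ be the non-negative Laplacian on functions, and put $U:=(\Delta+1)^{-1}|\Phi|$. This function is bounded in $L^2_2$, hence in every $L^q$ with $q<\infty$. By (\ref{aux}), Kato's inequality and the maximum principle, $|u_i|\leq U$ for all $i$.

Let $\delta_i$ be the $L^2_4$ norm of $p_i$; it controls the $C^1$ norm. We use the Weitzenb\"ock formula, and discard the term $\langle\mu(\Phi)\Phi,\Phi\rangle=|\mu(\Phi)|^2\geq0$. For a $p$-solution we get
\begin{align*}
\tfrac12\Delta|\Phi|^2+|\nabla_A\Phi|^2&\leq C(1+U^2)|\Phi|^2+C|\Phi|\sum_i\delta_i\big(|u_i|+|\nabla_Au_i|\big)\ ,\\
\tfrac12\Delta|u_i|^2+|\nabla_Au_i|^2&\leq|u_i||\Phi|\ .
\end{align*}
Hence the function $z:=|\Phi|^2+\sum\delta_i|u_i|^2$ satisfies
$$\Delta z\leq C(1+U^2)z\ ,\qquad\int z\leq C\ .$$
The potential is bounded in $L^q$ for some $q>2$, so Moser iteration bounds $\sup z$. It follows that $\Phi$, all $u_i$ and $F_A^+$ are bounded in $L^\infty$. Integrating the two inequalities bounds $\nabla_Au_i$ and $\nabla_A\Phi$ in $L^2$. All bounds are uniform in $i$.

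The Chern-Weil formula
\begin{equation}\label{cw}
\|F_A^-\|^2-\|F_A^+\|^2=8\pi^2\big(c_2(E)-\ell-\tfrac12w^2\big)
\end{equation}
now bounds $\ell$ and $\|F_A\|$. For a split connection, the bound on $\|F_A\|$ leaves finitely many possibilities for $a_1$ and $a_2$. This proves (1).

\subsection{Limits}

Write $\gamma_n=(A_n,\Phi^{(n)})$. After passing to a subsequence, the measures $|F_{A_n}|^2$ converge. Let $S$ be the finite set of points at which the limit has an atom of mass at least Uhlenbeck's constant. Near any other point there are Coulomb gauges in which the connection forms are small in $L^2_1$ \cite{U1}. The $L^\infty$ bound on $F^+_{A_n}$ gives interior $L^q_1$ bounds for all $q<\infty$. Elliptic bootstrapping in the monopole equations and in (\ref{aux}) gives interior $L^2_5$ bounds. Since $p_n\to p$ in $\cP$, it also gives $L^2_5$ convergence of a subsequence. Patching the gauges as in \cite[section 4.4]{DK}, we obtain a limit $(A,\Phi,(u_i))$ on $X\setminus S$, which satisfies the equations with parameter $p$.

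The limit has square integrable curvature. By \cite[Theorem 2.1]{U2}, a connection with this property on a small punctured 4-ball is gauge equivalent to an $L^2_1$ connection on the ball. We may take it in Coulomb gauge, with small norm. Since $F_A^+$ is bounded, it is then of class $L^q_1$ near the center, for all $q<\infty$. The sections $\Phi$ and $u_i$ are bounded and have square integrable derivatives, so they satisfy their equations weakly across $S$. Bootstrapping again, we obtain a $p$-solution $\gamma$ of class $L^2_5$ on a bundle $E'$ over $X$. Its auxiliary sections are the $u_i$, because (\ref{aux}) has a unique solution.

The bundles $E'$ and $E_\ell$ agree outside $S$, so $E'=E_{\ell'}$ for some integer $\ell'$. The functions $|F^+_{A_n}|$ converge in $L^2$, by dominated convergence. By (\ref{cw}) and Fatou's lemma, $\ell'\geq\ell$, with equality exactly when $S=\emptyset$. In that case the convergence is in $L^2_5$ on $X$. The integrands which define the $\xi_j$ are bounded in $L^2$ and converge locally uniformly outside $S$. Hence $\xi_j(\gamma_n)\to\xi_j(\gamma)$.

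Finally, a family of closed 2-forms which is bounded in $L^2$, and whose self-dual parts are bounded in $L^\infty$, is bounded in every $L^q$, $q<\infty$. This follows from the Hodge decomposition and the elliptic estimate for $d^*\oplus d^+$. If the $A_n$ are split, we conclude that $S=\emptyset$, which completes the proof of (3).

In general the same remark applies to $\det A_n$. Its connection forms in Coulomb gauge are bounded in $L^q_1$, so a subsequence converges uniformly on $X$. The isomorphisms with $\cL_w$ which realize these gauges then subconverge, locally uniformly outside $S$. The limit has bounded covariant derivative, so it extends over $S$, and it puts $\det A$ in Coulomb gauge. By dominated convergence the sections $\Phi^{(n)}_1\wedge\Phi^{(n)}_2$ converge in $L^2$ in these gauges. Thus $\varpi(\gamma_n)\to\varpi(\gamma)$ when $\gamma$ is non-degenerate.
\qed

\end{document}
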